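\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\hat h}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{conjecture}{Conjecture}

\title{The Conley Conjecture for Fano Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

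\begin{document}

\maketitle

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a smooth Fano hypersurface of degree at least three has infinitely many periodic points. No nondegeneracy is assumed, and the same holds for complete intersections with an equation of degree at least three. Consequently the Conley conjecture fails for a smooth projective hypersurface exactly when it is a hyperplane or a quadric. The proof uses quantum Steenrod operations to carry the hypergeometric equation of rational Gromov--Witten theory into filtered Floer cohomology, where it determines a spectral invariant.
\end{abstract}

\section{Introduction}

This paper determines which smooth projective hypersurfaces satisfy the Conley conjecture, by combining equivariant Floer theory in positive characteristic with the differential equation satisfied by their rational Gromov--Witten invariants.

Let $(M,\omega)$ be a closed symplectic manifold. We say that the \emph{Conley conjecture holds} for $M$ if every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points. It fails when $M$ has a Hamiltonian circle action with isolated fixed points, as projective spaces and quadrics do. Following Hingston \cite{Hin} and Ginzburg \cite{Gin}, Ginzburg and G\"urel \cite{GG19} proved that it holds whenever no class in $\pi_2(M)$ has both positive area and positive Chern number. Beyond this topological condition, the guiding expectation has been the following.

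\begin{conjecture}[Chance--McDuff]
If the Conley conjecture fails for $M$, then the quantum product of $M$ differs from the cup product.
\end{conjecture}

Progress on this conjecture has centered on pseudorotations, the maps with the homologically minimal number of periodic points. Their existence forces a quantum Steenrod power of the point class to be deformed \cite{S20, S21, CGG, BSWX}, and Rezchikov \cite{Rez} showed how to pass from such deformations to the rational quantum product. These criteria leave open what happens on manifolds which have many rational curves but no circle action, and the basic examples are the Fano hypersurfaces of degree at least three. Seidel and Wilkins \cite{SW} observed that the cubic surface has no $\F_2$-pseudorotation. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} used this to prove that a $C^2$-generic Hamiltonian diffeomorphism of a certain product of cubic surfaces and $\CP^2$ has infinitely many periodic points.

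Our main theorem applies in all dimensions and to all Hamiltonian diffeomorphisms.

\begin{theorem}\label{thm:main}
Let $M\subset \CP^{n+m}$ be a smooth complete intersection of dimension $n\geq 1$ and multidegree $(d_1,\dots,d_m)$, with the Fubini--Study form. If some $d_i\geq 3$, then every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points. In particular, a smooth hypersurface has a Hamiltonian diffeomorphism with finitely many periodic points if and only if its degree is at most two.
\end{theorem}

Only the form of the quantum differential equation is used. Let $M^{2n}$ be closed, connected and monotone, with $[\omega]=c_1$ on $\pi_2(M)$ and minimal Chern number $N$. Suppose that $c_1=Nh$, where $h\in H^2(M;\Z)$ and $h^n\neq0$. In the small quantum product we weight a class $A$ by $q^{h\cdot A}$.

\begin{definition}\label{def:hyp}
$M$ is \emph{hypergeometric with parameters} $\beta_1,\dots,\beta_{n+1-N}\in\Q\cap(0,1)$ if there are rational numbers $a\ne0$ and $c$, with $c=0$ unless $N=1$, for which the following holds. Put $\hh=h+cq$ and $\nabla=tq\partial_q+\hh\,*$. Then
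\begin{equation}\label{eq:hyp}
\nabla^{n+1}1=aq\prod_i(\nabla+\beta_it)\,1,
\end{equation}
and $\hh\,*$ has exactly $N$ nonzero eigenvalues on rational quantum cohomology, counted with multiplicity.
\end{definition}

\begin{theorem}\label{thm:hyp}
If $M$ is hypergeometric and $b=\min_i\beta_i$ is less than $1/2$, then the Conley conjecture holds for $M$.
\end{theorem}

\begin{remark}
The inequality is sharp, since a quadric is hypergeometric with the single parameter $1/2$. Intersections of two or more quadrics also have $b=1/2$, and we prove nothing about them.
\end{remark}

Suppose that $\phi$ has finitely many periodic points. Section \ref{sec:review} reviews the quantum Steenrod operations, states the properties of their Floer-theoretic counterpart, and attaches to the large iterates $\phi^k$ a spectral invariant $\tau_0(k)$, which is superadditive in $k$. Section \ref{sec:jump} computes $\tau_0(k)$ as the first passage time of a walk on $\Z$. The walk steps down at places given by the mean indices of $\phi^k$, and steps up at places given by the $\beta_i$. When a downward step moves past the first upward step, $\tau_0$ jumps. Section \ref{sec:floer} establishes the properties of filtered Floer cohomology that we use, and Section \ref{sec:flat} constructs the quantum connection on it. Granting these results, we can prove the two theorems.

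\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Suppose that $\phi$ has finitely many periodic points. By Lemma \ref{lem:tau}, $\tau_0(2k)\geq 2\tau_0(k)$ for every large prime $p$ under consideration and every $k\geq k_0(p)$. By Proposition \ref{prop:jump}, this fails for some $p$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h$ be the hyperplane class and $N=n+m+1-\sum d_i$, so that $c_1=Nh$. If $N\leq0$, apply \cite{GG19}. Otherwise $n\geq2$, and Givental's mirror theorem \cite{Giv96} gives \eqref{eq:hyp} with parameters $j/d_i$ for $0<j<d_i$. Here $a=\prod d_i^{d_i}$, and $c=\prod d_i!$ if $N=1$. The span of the powers of $h$ contributes $N$ nonzero eigenvalues. The operator $\hh\,*$ preserves the primitive cohomology and vanishes on it. For $N\geq2$ this holds for degree reasons; for $N=1$ see \cite{Shd} for hypersurfaces and \cite{Ke} in general. So $M$ is hypergeometric with $b=1/\max d_i\leq 1/3$.
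\end{proof}

Several ingredients are borrowed. The augmented action comes from \cite{GG09}, and the growth of bars under iteration from Shelukhin's work on the Hofer--Zehnder conjecture \cite{S22}. The connection of Section \ref{sec:flat} is a $\Z/p$-equivariant version of those of Givental \cite{Giv95} and Seidel \cite{Sei18}, and its covariant constancy is proved by the method of \cite{SW}. Lemma \ref{lem:det} adapts the determinant of the Mellin transform of Loeser and Sabbah \cite{LS}. The walk is the interlacing diagram familiar from hypergeometric monodromy and Hodge numbers \cite{BH, Fed}.

\section{Review of Quantum Steenrod Operations}\label{sec:review}

From now on $M$ is as in Theorem \ref{thm:hyp}. Let $p$ be a large prime congruent to $1$ modulo the denominators of the $\beta_i$, and let $K=\F_p$. \emph{All degrees are half of the cohomological degree.} Thus $\deg q=N$, and the generators $t,\theta$ of $H^*(B\Z/p;K)$ have degrees $1$ and $1/2$. Put
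\[
Q=QH^*(M;K[q^{\pm1}]),\qquad \cQ=Q[t,\theta],
\]
and let $\cQ^{\ev}$ be the part of $\cQ$ of integer degree.

Setting $t=0$ in \eqref{eq:hyp} gives $\hh^{n+1}=aq\hh^{n+1-N}$. So $e=(\hh^N/aq)^n$ is an idempotent, $\hh$ is nilpotent on $(1-e)Q$, and $eQ=K[\hh^{\pm1}]e$. In particular, every nonzero homogeneous element of $eQ$ is invertible in $eQ$. The elements $1,\nabla1,\dots,\nabla^n1$ form a basis of a $K[q^{\pm1},t]$-module $\cH$, which is a direct summand of $\cQ^{\ev}$ and is preserved by $\nabla$.

A \emph{connection} on a graded $K[q^{\pm1},t]$-module is a $K[t]$-linear operator $\nabla$ of degree one with $\nabla q=q(\nabla+t)$. Its \emph{$p$-curvature} $\psi=\nabla^p-t^{p-1}\nabla$ is $K[q^{\pm1},t]$-linear.

Seidel and Wilkins \cite{SW} attach to each homogeneous $z\in Q$ an endomorphism $\Sigma_z$ of $\cQ$ of degree $p\deg z$. It is additive in $z$, and, up to signs for odd classes,
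\[
\Sigma_{qz}=q^p\Sigma_z,\qquad \Sigma_z\Sigma_{z'}=\Sigma_{z*z'},\qquad \Sigma_z\nabla=\nabla\Sigma_z .
\]
Modulo $(t,\theta)$ it is multiplication by $z^p$. For $z\in H^*(M;K)$, its reduction modulo $q$ is the cup product with the total Steenrod power of $z$. The following is a case of the relation between these operations and $p$-curvature studied in \cite{Lee, Che}.

\begin{lemma}\label{lem:pcurv}
On $\cQ$ we have $\psi=\Sigma_{\hh}$.
\end{lemma}
\begin{proof}
The difference has degree $p$, commutes with $\nabla$, and vanishes modulo $q$ and modulo $(t,\theta)$. By \cite[Lemma 1.2]{SW} it is divisible by $q^p$, so it kills $1$ for degree reasons. It also commutes with every $\Sigma_z$. The elements $\Sigma_z(1)$ and $\theta\Sigma_z(1)$ span $\cQ$ over $K(q,t)$, because the total Steenrod power is invertible after inverting $t$.
\end{proof}

\paragraph{The Floer-theoretic counterpart.}
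Suppose that $\phi$ has finitely many periodic points. Passing to an iterate, we assume that all of them are fixed, and that no eigenvalue of $d\phi$ at a fixed point is a nontrivial root of unity. We consider only fixed points with contractible orbit and nonzero local Floer cohomology $HF^{loc}(x;\Q)$. For large $p$, the dimension of $HF^{loc}(x^k;K)$ equals that of $HF^{loc}(x;\Q)$ for all $k\geq1$ \cite{GG10}. \emph{Sums and counts over fixed points $x$ are always taken with this dimension as multiplicity.}

Fix a capping of each $x$. Our conventions are such that recapping by $q$ adds $N$ to both the degree and the action $\cA$. Let $\lambda_x$ be the mean index divided by $2N$, with the sign for which the local Floer cohomology of $q^ix^k$ lies in degrees
\begin{equation}\label{eq:support}
N(k\lambda_x+i)+[0,n].
\end{equation}
The \emph{level} $\ell_x=N\lambda_x-\cA(x)$ does not depend on the capping. Passing to a further iterate, we assume that the multiples of $(\lambda_x)_x$ are dense in a \emph{connected} subgroup of $\prod_x\R/\Z$.

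The modules below carry non-archimedean valuations with $\val q=1$ and $\val t=0$. A basis is \emph{orthogonal} if the valuation of every linear combination is the minimum of the valuations of its terms.

\begin{proposition}\label{prop:floer}
For each large $p$ there is a $k_0$ with the following property. For $k\geq k_0$ and each level $\ell$ there are a graded $Q$-module $V_k^\ell$ and a graded $K[q^{\pm1},t]$-module $E_k^\ell$ with a connection. They are free, over $K[q^{\pm1}]$ and $K[q^{\pm1},t]$ respectively, of rank $\#\{x:\ell_x=\ell\}$. They have valuations, and they satisfy the following.
\begin{enumerate}
\item[(a)] $V_k^\ell$ has a homogeneous orthogonal basis whose valuations are the numbers $k\lambda_x$ with $\ell_x=\ell$. Its elements satisfy $0\leq\deg-N\val\leq n$, and $\hh$ does not decrease valuations. No element has both degree and valuation zero. The module $E_k^\ell$ has an orthogonal basis of elements of integer degree with $0\leq \deg-N\val\leq n+1$.
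\item[(b)] There is a level $\ell_0$ such that $eV_k^\ell=0$ for $\ell\ne\ell_0$. There are surjections of graded $Q$-modules $\pi:V_k^{\ell_0}\to eQ$ with kernel $(1-e)V_k^{\ell_0}$. There are products $V_k^{\ell_0}\times V_l^{\ell_0}\to V_{k+l}^{\ell_0}$ of degree zero, with $\val(yy')\geq\val y+\val y'$ and $\pi(yy')=\pi(y)\pi(y')$.
\item[(c)] Each homogeneous $y\in V_k^\ell$ defines a linear map $\Sigma_y:\cH\to E_k^\ell$ commuting with $\nabla$. It is additive in $y$, with $\Sigma_{qy}=q^p\Sigma_y$ and $\Sigma_{\hh y}=\Sigma_y\psi$. Put $F(y)=\Sigma_y(1)$. Then $\val F(y)=p\val y$, and $F$ takes a homogeneous orthogonal basis to an orthogonal basis of $E_k^\ell/(t-1)$ over $K((q))$.
\item[(d)] $E_k^\ell\cong E_{k+1}^\ell$ as graded modules with connection.
\item[(e)] $\cQ^{\ev}$ has a filtration preserved by $\nabla$, with successive quotients $Z^\ell/B^\ell$. Here $B^\ell\subset Z^\ell\subset E_k^\ell$ are preserved by $\nabla$, and $E_k^\ell/B^\ell$ and $E_k^\ell/Z^\ell$ have no $t$-torsion. After inverting $\psi$ this gives an isomorphism $\cQ^{\ev}[\psi^{-1}]\cong E_k^{\ell_0}[\psi^{-1}]$, which takes $\Sigma_{\pi(y)}(1)$ to $F(y)$.
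\end{enumerate}
\end{proposition}

This is proved in Sections \ref{sec:floer} and \ref{sec:flat}. There are finitely many levels, so we may restrict to an infinite set of primes for which $\ell_0$ is the same. For $j\in\Z$ and $k\geq k_0$ define
\[
\tau_j(k)=\max\{\val y:\ y\in V_k^{\ell_0}\text{ is homogeneous of degree }j,\ \pi(y)\neq0\}.
\]

\begin{lemma}\label{lem:tau}
We have $\tau_j(k)\leq j/N$, and $\tau_j(k)\in k\lambda_x+\Z$ for some $x$ of level $\ell_0$. Moreover $\tau_0(k)<0$ and $\tau_0(2k)\geq2\tau_0(k)$.
\end{lemma}
\begin{proof}
The first three claims follow from (a). For the last, square an element realizing $\tau_0(k)$ and use (b).
\end{proof}

\section{Spectral Invariants must Jump}\label{sec:jump}

This section is algebraic. Its goal is the following.

\begin{proposition}\label{prop:jump}
For $p$ large there is a $k\geq k_0$ with $\tau_0(2k)<2\tau_0(k)$.
\end{proposition}

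Throughout, \emph{bounded} and $O(\cdot)$ refer to constants independent of $p$ and $k$. Two multisets in $K=\Z/p$ are \emph{close} if they can be matched so that paired elements are at bounded distance along the cycle $\Z/p$.

\begin{lemma}\label{lem:close}
Let $P,P',f\in K[D]$ be nonzero polynomials of bounded degree which split over $K$, and suppose that $P(D)f(D-1)=P'(D)f(D)$. Then the roots of $P$ and of $P'$ are close.
\end{lemma}
\begin{proof}
We have $\ord_sP-\ord_sP'=\ord_sf-\ord_{s-1}f$. So $P$ and $P'$ have equally many roots in any arc $(s_0,s_1]$ with $f(s_0)f(s_1)\neq0$. The cycle can be cut into such arcs of bounded length.
\end{proof}

\paragraph{Exponents at infinity.}
Call a finitely generated graded module $E$ with connection \emph{admissible} if it lies in integer degrees, has no $t$-torsion, and satisfies $\psi^n(\psi^N-aq^p)=0$. By Lemma \ref{lem:pcurv} and Proposition \ref{prop:floer}(c), the modules $\cH$, $\cQ^{\ev}$ and $E_k^\ell$ are admissible. All modules we consider have bounded rank.

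Put $W=E/(t-1)$ and let $D$ be the operator on $W$ induced by $\nabla$. Thus $Dq=q(D+1)$ and $\psi=D^p-D$. Let $\Fil^j\subset W$ be the image of the degree $j$ part of $E$. This is an increasing filtration with $q\Fil^j=\Fil^{j+N}$ and $D\Fil^j\subset\Fil^{j+1}$. The idempotent $(\psi^N/aq^p)^n$ gives a splitting of filtered modules
\[
W=W^{\nil}\oplus W^{\inv},
\]
with $\psi^n=0$ on the first summand and $\psi^N=aq^p$ on the second. A \emph{stable lattice} is a $D$-invariant $K[[q^{-1}]]$-lattice $\Lambda\subset W^{\nil}\otimes K((q^{-1}))$ lying between $\Fil^{-C}$ and $\Fil^C$, with $C$ bounded. The eigenvalues of $D$ on $\Lambda/q^{-1}\Lambda$ lie in $K$, since $\psi$ is nilpotent. We call them the \emph{exponents} of $E$.

\begin{lemma}\label{lem:exp}
Stable lattices exist. Up to closeness, the exponents do not depend on the lattice, and are additive in short exact sequences of admissible modules. The exponents of $\cH$ are the elements $-\beta_i\equiv\beta_i(p-1)$ of $K$.
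\end{lemma}
\begin{proof}
For existence we use the argument of G\'erard and Levelt \cite{GL}. Let $r$ be the rank and $w\in\Fil^0W^{\nil}$. Since $(D^p-D)^n=0$, the $K[[q^{-1}]]$-module spanned by all $D^iw$ is finitely generated, hence free of rank at most $r$. Modulo $q^{-1}$ it is a cyclic $K[D]$-module, so by Nakayama's lemma it is spanned by $w,\dots,D^{r-1}w$. Therefore $\sum_iD^i\Fil^0\subset\Fil^r$, and this sum is a stable lattice.

If $\Lambda\subset\Lambda'$ are stable lattices, compute the characteristic polynomial of $D$ on $\Lambda'/q^{-1}\Lambda$ in two ways and apply Lemma \ref{lem:close}. In general compare both lattices with their sum. A short exact sequence of modules without $t$-torsion is strict for $\Fil$. So a stable lattice in the middle term induces stable lattices in the outer terms, which gives additivity.

For $\cH$, let $u_0$ be the component of $1$ in $W^{\nil}$ and put $P_0(D)=\prod_i(D+\beta_i)$. The lattice $\Lambda$ generated by the $D^iu_0$ is stable. By \eqref{eq:hyp}, $P_0(D)u_0=a^{-1}q^{-1}D^{n+1}u_0$. So $\Lambda/q^{-1}\Lambda$ is a cyclic $K[D]$-module killed by $P_0$. Its dimension is $n+1-N=\deg P_0$, so its characteristic polynomial is $P_0$.
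\end{proof}

\paragraph{Exponents at zero.}
Now let $E=E_k^\ell$, and let $L=\{w\in W:\val w\geq0\}$.

\begin{lemma}\label{lem:zero}
$D$ preserves $L$. Its eigenvalues on $L/qL$ are $-\lfloor pk\lambda_x\rfloor$, for $x$ of level $\ell$.
\end{lemma}
\begin{proof}
On $\cH/(t-1)$, the operator $\psi$ reduces modulo $q$ to $-h\cup$. So $1,\psi1,\dots,\psi^n1$ is a basis over $K[[q]]$, and $D1\equiv-\psi1$ modulo $q$. Applying $\Sigma_y$ gives
\[
DF(y)=-\psi F(y)+(\text{terms of valuation at least }p\val y+1),\qquad \psi F(y)=F(\hh y).
\]
So $D$ does not decrease valuations. On the associated graded space it equals $q\partial_q-\psi$, where $q\partial_q$ is taken in the basis $F(y)$ given by (a) and (c). The two operators commute, because the matrix of $\psi$ has entries in $K[q^{\pm p}]$. The operator $\psi$ is nilpotent there, because $\hh^{n+1}$ strictly increases valuations by (a). Thus $q^iF(y)$ contributes the eigenvalue $i$. If $\val y=k\lambda_x$, its valuation lies in $[0,1)$ exactly when $i=-\lfloor pk\lambda_x\rfloor$.
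\end{proof}

If $\ell\neq\ell_0$ then $W^{\inv}=0$, by (b) and (c). If $\ell=\ell_0$, then (e) identifies $W^{\inv}$ with the corresponding summand for $\cQ^{\ev}$, which has rank $N$ and is contained in $\cH/(t-1)$. Let $u\in W^{\inv}$ correspond to the component of $1$. It generates $W^{\inv}$ under $q^{\pm1}$ and $D$, and
\begin{equation}\label{eq:u}
D^{n+1}u=aP_0(D-1)\,qu .
\end{equation}
The associated graded space of $W^{\inv}$ for $\Fil$ is $eQ$, on which $D$ acts as $\hh$. So $W^{\inv}$ is a torsion-free $K[D]$-module. It has rank one, since both it and $K[D,\psi^{-1}]$ have rank $Np$ over $K[q^{\pm p}]$. For $w\in W^{\inv}\otimes K(D)$ we write $w/u\in K(D)$ for the ratio. For $w\in W^{\inv}$, the degree of this rational function is the filtration degree of $w$.

Let $R$ be the characteristic polynomial of $D$ on $L/qL$. Choose a stable lattice $\Lambda$ containing $\Fil^{N+n+1}W^{\nil}$, and identify it with its intersection with $W^{\nil}$. Let $P$ be the characteristic polynomial of $D$ on $q\Lambda/\Lambda$. Its roots are close to the exponents of $E$.

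\begin{lemma}\label{lem:det}
If $\ell\neq\ell_0$, the roots of $P$ and of $R$ are close. If $\ell=\ell_0$, there are $g\in W^{\inv}$ and a polynomial $\chi$ of bounded degree with roots in $K$, such that the following hold for $\bar g=\chi(D)^{-1}g$.
\begin{enumerate}
\item[(i)] The projection of $L$ to $W^{\inv}$ is $\sum_{i\geq0}K[D]\,q^ig$.
\item[(ii)] $R(D)\bar g$ is a nonzero constant multiple of $P(D)\,q\bar g$.
\item[(iii)] The rational function $\bar g/u$ has bounded degree, and all its zeros and poles lie in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\cN(L,\Lambda)=L\cap(\Lambda\oplus W^{\inv})$. This is a $K[D]$-module with torsion submodule $L\cap\Lambda$. By (a), the space $L\cap\Fil^j$ has bounded dimension for bounded $j$. So the characteristic polynomial $\chi$ of $D$ on $L\cap\Lambda$ has bounded degree. Its roots lie in $K$.

By (a) and the choice of $\Lambda$, we have $qL+\Lambda+W^{\inv}=W$. Hence
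\begin{equation}\label{eq:quotients}
\cN(L,\Lambda)/\cN(qL,\Lambda)\cong L/qL,\qquad \cN(qL,q\Lambda)/\cN(qL,\Lambda)\cong q\Lambda/\Lambda .
\end{equation}
Also $\cN(qL,q\Lambda)=q\,\cN(L,\Lambda)$. If $W^{\inv}=0$, these modules are finite-dimensional and \eqref{eq:quotients} gives $R(D)\chi(D-1)=P(D)\chi(D)$. Lemma \ref{lem:close} then proves the first claim.

Let $\ell=\ell_0$. The $K[q]$-module $L$ is generated by the multiples $q^i$ of basis elements which have valuation in $[0,1)$. These have bounded degree and lie in $\cN(L,\Lambda)$. So the projection of $\cN(L,\Lambda)$ to $W^{\inv}$ contains a nonzero element whose degree is bounded above. Conversely, suppose $w\in\cN(L,\Lambda)$ projects to a nonzero element of degree $-j<0$. Then $w,Dw,\dots,D^jw$ are linearly independent and lie in $L\cap(\Lambda+\Fil^0)$, so $j$ is bounded. Let $g$ be a nonzero element of least degree in the projection. Since each graded piece of $W^{\inv}$ is one-dimensional, the projection is $K[D]g$. This proves (i) and the bound on the degree.

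A finitely generated $K[D]$-module of rank one has a \emph{determinant}, defined up to $K^\times$: divide a generator of its free quotient by the characteristic polynomial of its torsion. Passing to a submodule of finite codimension multiplies the determinant by the characteristic polynomial of the quotient. The determinants of $\cN(L,\Lambda)$ and $q\,\cN(L,\Lambda)$ are $\bar g$ and $q\bar g$. Computing that of $\cN(qL,\Lambda)$ from the two halves of \eqref{eq:quotients} gives (ii).

Finally, the roots of $R$, $P$, $P_0$ and $\chi$ lie in $K$. By (ii) and \eqref{eq:u}, at a point outside $K$ all the ratios $q^ig/u$ have the same order, and all the ratios $q^iu/u$ have order zero. Each of the families $\{q^ig\}$ and $\{q^iu\}$ spans $W^{\inv}$ over $K[D]$. So the common order is zero.
\end{proof}

\paragraph{The walk.}
Let $\ell=\ell_0$. For $s\in\Z$ and nonzero $w\in W^{\inv}\otimes K(D)$, put
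\[
\nu_s(w)=\ord_{D=0}\,(q^{-s}w/u).
\]
The relations $Dq=q(D+1)$ and $\psi^N=aq^p$ give
\[
\nu_s(f(D)w)=\nu_s(w)+\ord_sf,\qquad \nu_s(qw)=\nu_{s-1}(w),\qquad \nu_{s+p}(w)=\nu_s(w)-N .
\]
By \eqref{eq:u} and Lemma \ref{lem:det}(ii),
\begin{align}
\nu_s(u)&=\#\{i:\beta_i(p-1)<s\}\qquad (0\leq s<p),\label{eq:walku}\\
\nu_s(\bar g)-\nu_{s-1}(\bar g)&=\ord_sP-\ord_sR .\label{eq:walkg}
\end{align}
We have $\nu_s(g)\geq\nu_s(\bar g)$, with equality except at a bounded number of residues $s$ modulo $p$.

\begin{lemma}\label{lem:passage}
$-\lfloor p\,\tau_j(k)\rfloor=\min\{s\in\Z:\nu_s(g)\leq j\}$.
\end{lemma}
\begin{proof}
Choose a homogeneous orthogonal basis of $V_k^{\ell_0}$ which contains a basis of $\ker\pi$. By (c), its image under $F$ is an orthogonal basis of $W$ over $K((q))$ which contains a basis of $W^{\nil}$. If $\pi(y)=\hh^je$, then $F(y)$ projects to $\psi^ju$, by (e) and Lemma \ref{lem:pcurv}. So $p\,\tau_j(k)$ is the largest valuation of an element of $W$ projecting to $\psi^ju$. By Lemma \ref{lem:det}(i), for $i\in\Z$ we have $p\,\tau_j(k)\geq i$ if and only if
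\[
\psi^ju\in\sum_{i'\geq i}K[D]\,q^{i'}g .
\]
This can be checked one point of the $D$-line at a time, and by Lemma \ref{lem:det}(iii) only the points of $K$ matter. The condition is therefore
\[
j+\nu_s(u)\geq\min_{s'\leq s-i}\nu_{s'}(g)\qquad\text{for }0\leq s<p .
\]
The right side is nonincreasing in $s$, and by \eqref{eq:walku} the left side is smallest at $s=0$, where it equals $j$. So the condition holds if and only if $\nu_{s'}(g)\leq j$ for some $s'\leq-i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jump}]
Write $\alpha_x=\alpha_x(k)$ for the representative of $-k\lambda_x$ in $(-\frac12,\frac12]$, and $\sigma=s/p$. By Lemma \ref{lem:zero}, the roots of $R$ are within bounded distance of the numbers $p\alpha_x$. Let $r$ be the rank of $E_k^{\ell_0}$, and write $\{\cdot\}$ for the fractional part.

\emph{Step 1: locating the upward steps.} Choose $k_1\geq k_0$ with $|\alpha_x(k_1)|\leq1/p$ for all fixed points $x$. By Lemma \ref{lem:det}, the exponents of $E_{k_1}^\ell$ are within bounded distance of $0$ for all $\ell\neq\ell_0$. By (e) and Lemma \ref{lem:exp}, the numbers $\beta_i(p-1)$ are close to a sub-multiset of the exponents of $\bigoplus_\ell E_{k_1}^\ell$. They are far from $0$, so they are accounted for by the level $\ell_0$. That level has $r-N$ exponents. By (d) we conclude that, for \emph{every} $k\geq k_0$, the roots of $P$ are close to the multiset consisting of the $\beta_i(p-1)$ and further elements $\gamma_1,\dots,\gamma_{r-n-1}$ which do not depend on $k$.

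From now on $x$ ranges over the fixed points of level $\ell_0$. The function $\nu_s(\bar g)-\nu_s(u)$ has period $p$. Its sum over a period is bounded, by Lemma \ref{lem:det}(iii), and its jumps are given by \eqref{eq:walku} and \eqref{eq:walkg}. Hence, outside a bounded number of exceptional residues $s$,
\begin{equation}\label{eq:saw}
\nu_s(g)-\nu_s(u)=\sum_x\{\sigma-\alpha_x\}-(n+1)\{\sigma\}-\sum_l\{\sigma-\gamma_l/p\}+O(1/p).
\end{equation}
Indeed, without the error term the right side is a step function of mean zero, and it has the same jumps as $\nu_s(\bar g)-\nu_s(u)$ up to bounded displacements.

Apply this with $k=k_1$ and with a bounded, nonexceptional $s\geq2$. It gives
\[
\nu_s(g)=-\sum_l\{\sigma-\gamma_l/p\}+O(1/p).
\]
But $\tau_{-1}(k_1)\leq-1/N$, so $\nu_s(g)\geq0$ by Lemma \ref{lem:passage}. Therefore every $\gamma_l$ is within bounded distance of $0$. For all $k\geq k_0$ and all nonexceptional $s$ with $0<\sigma<\frac12$, equation \eqref{eq:saw} now reads
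\begin{equation}\label{eq:count}
\nu_s(g)=\#\{i:\beta_i<\sigma\}+\#\{x:\alpha_x>\sigma\}-\sum_x\alpha_x+O(1/p).
\end{equation}

\emph{Step 2: before the first upward step.} Let $G$ be the closure of the multiples of $(\lambda_x)_x$ in $\prod_x\R/\Z$. It is a connected torus, and the points $(\alpha_x(k))_x$ with $k\geq k_0$ are dense in it.

Suppose $G$ is trivial. Then \eqref{eq:count} gives $\nu_s(g)=0$ for some bounded $s$, so $\tau_0(k)\geq-O(1/p)$. This is impossible, because in this case $\tau_0(k)$ is a negative integer by Lemma \ref{lem:tau}.

So we may choose, independently of $p$, a vector $v=(v_x)$ in the Lie algebra of $G$ with $v_x\neq0$ whenever $\lambda_x\notin\Z$. After rescaling, possibly by a negative number, $\max v_x=\max|v_x|=1$. For $0<\rho<b$, choose $k$ with $\alpha_x(k)=\rho v_x+O(1/p)$. At every nonexceptional $s$ with $\sigma$ between $\max\alpha_x$ and $b$, we get $\nu_s(g)=-\rho\sum v_x+O(1/p)$. The left side is an integer, while $\rho$ is arbitrary and $p$ is arbitrarily large. Hence $\sum v_x=0$, and $\nu_s(g)=0$ at these $s$. Lemma \ref{lem:passage} gives
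\begin{equation}\label{eq:before}
\tau_0(k)\geq-\rho-O(1/p).
\end{equation}

\emph{Step 3: after the first upward step.} Fix $\rho$ with $b<\rho<\min(2b,\frac12)$ such that none of the numbers $\rho v_x$ equals any $\beta_i$. This is where $b<\frac12$ is used. Choose $k\geq k_0$ with $\alpha_x(k)=\frac12\rho v_x+O(1/p)$, so that $\alpha_x(2k)=\rho v_x+O(1/p)$. Suppose that $\tau_0(2k)\geq2\tau_0(k)$. By \eqref{eq:before} and Lemma \ref{lem:tau},
\[
0<-\tau_0(2k)\leq\rho+O(1/p),\qquad -\tau_0(2k)\equiv\alpha_x(2k)\pmod 1\quad\text{for some }x.
\]
If $v_x=0$ then $\tau_0(2k)$ is an integer, which is impossible. If $v_x<0$ then $-\tau_0(2k)\geq1-\rho-O(1/p)$, which is also impossible. So $v_x>0$.

Consider the walk for the iterate $2k$, and let $T$ be the least $s$ with $\nu_s(g)\leq0$. By Lemma \ref{lem:passage}, $T=p\rho v_x+O(1)$. By Step 1 and the choice of $\rho$, no root of $P$ is within bounded distance of $T$, so $\nu_s(\bar g)$ is nonincreasing near $T$. Choose a nonexceptional $s>T$ at bounded distance from $T$ with $\nu_s(g)=\nu_s(\bar g)$. Then
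\[
0\geq\nu_T(g)\geq\nu_T(\bar g)\geq\nu_s(\bar g)=\nu_s(g)=\#\{i:\beta_i<\sigma\}+\#\{x':\alpha_{x'}(2k)>\sigma\},
\]
where $\sigma=\rho v_x+O(1/p)$. If $v_x=1$, the first count is positive, since $\rho>b$. If $v_x<1$, the second count is positive, since some $v_{x'}$ equals $1$. Either way we have a contradiction.
\end{proof}

\section{Filtered and Equivariant Floer Cohomology}\label{sec:floer}

This section proves Proposition \ref{prop:floer}, apart from the facts about the connection, which are collected in Proposition \ref{prop:flat} below.

Let $H$ be a one-periodic Hamiltonian generating $\phi$. We treat degenerate orbits in the usual way \cite{S22, BSWX}. Once $p$ and finitely many iterates are fixed, replace $H$ by a very small one-periodic perturbation making these iterates nondegenerate. Each capped orbit of the perturbation is near some $q^ix^k$, and we assign to it the action and the level of $q^ix^k$. Its degree lies in the range \eqref{eq:support}. The unperturbed action spectrum is discrete, so operations defined by flat Hamiltonian connections do not decrease this action. The spectral sequence of the action filtration starts from the local Floer cohomology.

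Let $C_k$ be the Floer complex of the $k$-th iterate over $K[q^{\pm1}]$, and let $C_0$ be a Morse complex. Let $X_k$ be the $\Z/p$-equivariant Floer complex of the $pk$-th iterate \cite{Sei15, SZ, S22}. It is generated by the elements $t^j\theta^\epsilon y$, where $y$ is a generator of $C_{pk}$. Actions are bounded below along the maps we use, so by monotonicity all sums of homogeneous elements are finite. The Tate cohomology is obtained by inverting $t$ and completing in the direction of increasing action.

A cycle $y\in C_k$ defines a chain map $\Sigma_y:\cQ\to X_k$. It counts solutions on the $p$-fold cover of the cylinder branched at one point, with $y$ at each of the $p$ inputs and with the argument from $\cQ$ inserted at the branch point. Thus $\Sigma_y(1)$ is the equivariant pants product of $y^{\otimes p}$. We use three known facts.

\begin{enumerate}
\item[(F1)] The Tate cohomology of $C^{\otimes p}$ is the Frobenius twist of $H(C)$ tensored with the Tate cohomology of a point, via $y\mapsto y^{\otimes p}$. This map is additive modulo $t$-torsion. For a filtered complex it multiplies actions by $p$ \cite{SZ, S22}.
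\item[(F2)] The equivariant pants product does not decrease action. On the local complexes of each isolated fixed point it is an isomorphism of Tate cohomology \cite{SZ}; see also \cite{S22, BSWX}.
\item[(F3)] The equivariant PSS map $\cQ\to X_k$ is a homotopy equivalence. It takes $\Sigma_z(1)$ to $\Sigma_y(1)$ when $y$ represents $z\in Q$ \cite{Wil, BX}.
\end{enumerate}

\paragraph{Levels.}
The \emph{weight} of a generator of $C_k$ is its degree minus its action. By \eqref{eq:support}, a generator of level $\ell$ has weight in $k\ell+[0,n]$. Generators of $C_0$ have weight in $[0,n]$. The weight of a chain is the largest weight of its terms.

The differential, the cap product with $Q$, and the continuation maps between consecutive iterates raise weights by amounts independent of $k$. So do the standard homotopies relating them. For $k\geq k_0$ they therefore preserve the increasing filtration by levels. The same holds on $X_k$, for $k_0$ depending on $p$, because no equivariant operation lowers the degree in $(t,\theta)$. For an interval $I$ of levels we obtain subquotient complexes $C_k^I$ and $X_k^I$. By continuation, their cohomology does not depend on $k\geq k_0$.

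The pants product maps $(C_k^{\leq\ell})^{\otimes p}$ to $X_k^{\leq\ell}$. For $k\geq k_0$, it maps tensors with a factor of level less than $\ell$ to $X_k^{<\ell}$. So it induces a map $(C_k^\ell)^{\otimes p}\to X_k^\ell$, which by (F2) is an isomorphism of the action spectral sequences in Tate cohomology. Define
\[
V_k^\ell=H(C_k^\ell),\qquad E_k^\ell=\text{the part of }H(X_k^\ell)\text{ of integer degree}.
\]
On a fixed level, give the generators near $q^ix^k$ the valuation $k\lambda_x+i$, and those near $q^ix^{pk}$ the valuation $pk\lambda_x+i$. Up to an additive constant this is the action divided by $N$.

\begin{lemma}\label{lem:perfect}
For $k\geq k_0$, the action spectral sequences of $C_k^\ell$ and $X_k^\ell$ degenerate. For every interval $I$, the module $H(X_k^I)$ has no $t$-torsion.
\end{lemma}
\begin{proof}
The local Floer cohomologies of $x^k$ and $x^{pk}$ have the same dimension. By (F1) and (F2), the local equivariant cohomology of $x^{pk}$ is therefore free over $K[t]$, and surjects onto $HF^{loc}(x^{pk})$.

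Let $\delta(k)$ be the increase in action along the first nonzero differential in the spectral sequence of $C_k^\ell$. If it is finite, it is at most $n+1$ by \eqref{eq:support}. Whether it is finite does not depend on $k$, because neither the dimension of the first page nor that of the limit does. By (F1) and (F2), the first nonzero differential in the Tate spectral sequence of $X_k^\ell$ increases action by $p\,\delta(k)$. The first page before inverting $t$ is free over $K[t]$, so it has no earlier differential. It surjects onto the first page for $C_{pk}^\ell$, so $\delta(pk)\geq p\,\delta(k)$. Iterating shows that $\delta(k)=\infty$, and both spectral sequences degenerate.

By (F1), (F2) and the five lemma, $H(X_k^I)$ has rank $2\dim H(C_k^I)$ over $K[q^{\pm1},t]$. Here dimensions are taken over $K[q^{\pm1}]$. On the other hand,
\[
\dim H(X_k^I/t)\leq2\dim H(C_{pk}^I)=2\dim H(C_k^I).
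\]
Any $t$-torsion would make the left side exceed the rank.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:floer}]
The connection on $E_k^\ell$ is supplied by Proposition \ref{prop:flat}.

(a) By Lemma \ref{lem:perfect}, homogeneous lifts of the local classes form orthogonal bases. No completion is needed, because valuations are bounded above in each degree. For $E_k^\ell$ we use the lifts of the even local classes and of $\theta$ times the odd ones. The bounds follow from \eqref{eq:support}.

An element with degree and valuation zero would give a capped orbit of $\phi^k$ with mean index zero, whose local Floer cohomology is nonzero in the extreme degree. This is a symplectically degenerate maximum of $\phi^k$ or of its inverse. Its existence would imply that $\phi$ has infinitely many periodic points \cite[Theorem 1.18]{GG09}; see also \cite{BSWX}.

(b) We use an argument of Entov and Polterovich \cite{EP}, as in \cite{S22}. For homogeneous $z\in Q$, let $w_{\pm}(z)$ be the least weight of a cycle representing $z$ in $C_{\pm k}$. By Poincar\'e duality there is a homogeneous $z$ with $ez\neq0$ and $w_-(z)\leq n-w_+(e)$. The inverse of $ez$ in $eQ$ has weight at most $n$ in $C_0$. Hence
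\[
w_+(e)+w_-(e)\leq2n .
\]
Let $y_\pm\in C_{\pm k}$ be cycles representing $e$ with these weights. The action of $e$ on $C_k$ is homotopic to $y\mapsto y_+\cdot(y_-\cdot y)$, by a homotopy which raises weights by an amount independent of $k$. This composite passes through $C_0$. It therefore kills chains of weight less than $-w_-(e)$, and its image has weight at most $w_+(e)+n$. So $e$ acts as zero on $V_k^\ell$ unless $k\ell$ is within $3n$ of $w_+(e)$. For large $k$ this singles out one level $\ell_0$, which by continuation does not depend on $k$.

The long exact sequences now give isomorphisms $eV_k^{\ell_0}\cong eH(C_k^{\leq\ell_0})\cong eQ$, and these define $\pi$. Add a constant to $H$ so that $\ell_0=0$. The pants product maps $C_k^{\leq0}\otimes C_l^{\leq0}$ to $C_{k+l}^{\leq0}$. If one of the factors has negative level, then the product has negative weight, and hence negative level. So the product descends to $V^0$. It does not decrease action, it is $Q$-bilinear, and it is compatible with the product on $Q$. This proves (b).

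(c) Lift a cycle $y\in C_k^\ell$ to $C_k^{\leq\ell}$. Its differential has lower level, so $\Sigma_y$ is a chain map to $X_k^\ell$. Restrict it to $\cH$, first multiplying by $\theta$ if $y$ is odd. The claims about additivity, valuations and bases follow from (F1), (F2) and Lemma \ref{lem:perfect}. The identities $\nabla\Sigma_y=\Sigma_y\nabla$ and $\Sigma_{\hh y}=\Sigma_y\psi$ follow from Proposition \ref{prop:flat} and Lemma \ref{lem:pcurv}.

(d) The equivariant continuation maps are isomorphisms on each level. They commute with $\nabla$ by Proposition \ref{prop:flat}.

(e) By (F3) and Proposition \ref{prop:flat}, $\cQ\cong H(X_k)$ as modules with connection. The filtration of $H(X_k)$ by levels has successive quotients $Z^\ell/B^\ell$ in integer degrees, where
\[
Z^\ell=\ker\big(E_k^\ell\to H(X_k^{<\ell})\big),\qquad B^\ell=\ker\big(E_k^\ell\to H(X_k^{\geq\ell})\big).
\]
The two targets have no $t$-torsion by Lemma \ref{lem:perfect}.

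The argument for (c) applies equally to the half-integer degrees, so $\psi$ is nilpotent on $H(X_k^\ell)$ for $\ell\neq\ell_0$. Hence the maps from $H(X_k^{\leq\ell_0})$ to $H(X_k)$ and to $H(X_k^{\ell_0})$ become isomorphisms after inverting $\psi$. If $y=ey$, then $y$ is represented by a cycle of $C_k^{\leq\ell_0}$ whose class in $Q$ is $\pi(y)$, and the last claim follows from (F3). If $ey=0$, then $F(y)$ is killed by a power of $\psi$.
\end{proof}

\section{Covariant Constancy in Floer Cohomology}\label{sec:flat}

It remains to prove the following.

\begin{proposition}\label{prop:flat}
There is a chain map $\nabla$ on $X_k$ which preserves the filtration by levels and induces a connection on each $H(X_k^I)$. On cohomology it commutes with the equivariant continuation maps. It is intertwined with the connection on $\cQ$ by the equivariant PSS map and by the maps $\Sigma_y:\cQ\to H(X_k^\ell)$. Moreover $\Sigma_{\hh y}=\Sigma_y\Sigma_{\hh}$.
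\end{proposition}

\begin{proof}
We may ignore the term $cq$ in $\hh$, since multiplication by $q$ commutes with all of these maps.

\emph{The moduli spaces.} Recall that $X_k$ is defined using an invariant Morse function on $S^\infty$ \cite{SZ}. The differential counts pairs $(\gamma,u)$, where $\gamma$ is a gradient line in $S^\infty$ and $u:\R\times S^1\to M$ solves Floer's equation. The data at $(s,\tau)$ depend on $\gamma(s)$. The group $\Z/p$ acts on $\gamma$ and simultaneously rotates $S^1$.

The other maps count pairs $(\gamma,u)$ of the same kind, with $s$-dependent data. For the PSS map and for $\Sigma_y$, the end $s=-\infty$ is filled in by a point, at which a Morse trajectory in $M$ is attached. For $\Sigma_y$, the cylinder also has $p$ \emph{side punctures} on the circle $s=0$. These are permuted by $\Z/p$ and carry the input $y$.

We use generic almost complex structures. For the $s$-dependent equations we also use Hamiltonian perturbations which are supported in a compact part of the domain and are uniformly small over $S^\infty$. This makes the spaces of dimension at most one below regular. Monotonicity excludes sphere bubbling in them. If $N=1$ and the bubble carries a marked point, one also uses that spheres of Chern number one sweep out a set of codimension two, as for the usual quantum cap product.

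Choose a closed oriented submanifold $Y\subset M$ dual to $h$ and disjoint from the orbits. For a capped loop disjoint from $Y$, let $\iota$ be the intersection number of the cap with $Y$. Recapping by $q$ adds $1$ to $\iota$.

Choose also a generic equivariant function $f:S^\infty\to\C$, with zero set $Z$. The quotient of $Z$ is dual to the Euler class of the standard character. So, on the cohomology of each $X_k^I$, multiplication by $t$ is given by counting parametrized pairs $(\gamma,u)$ with $\gamma(0)\in Z$. We fix the sign of $t$ below. Away from $Z$, the argument $\arg f$ singles out a point of $S^1$, compatibly with the action of $\Z/p$.

\emph{The connection.} For a real number $s$, consider the following two counts of pairs $(\gamma,u)$.
\begin{enumerate}
\item[(i)$_s$] Pairs with $u(s,\arg f(\gamma(s)))\in Y$.
\item[(ii)$_s$] Pairs with $\gamma(s)\in Z$, each counted with multiplicity $\iota(u(s,\cdot))$. The loop is capped by the caps of the inputs lying below $s$, together with the part of $u$ below $s$.
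\end{enumerate}
Define $\nabla$ to be the sum of (i)$_0$ and (ii)$_0$, over parametrized solutions of the equation for the differential.

Consider the one-dimensional spaces. Those of type (i) have the usual ends given by breaking. They have further ends where $\gamma(0)$ reaches $Z$, at which the limit of $\arg f$ may be any point of the circle. These ends correspond to pairs with $\gamma(0)\in Z$ for which the loop $u(0,\cdot)$ meets $Y$. Such pairs are exactly the points of the spaces of type (ii) at which the multiplicity jumps by $\pm1$. We fix the coorientation of $Z$, and hence the sign of $t$, so that the two contributions cancel. The multiplicity is unchanged by breaking, since the cap of an intermediate orbit is the induced one. So $\nabla$ is a chain map.

It has degree one, and it decreases neither the action nor the degree in $(t,\theta)$. So it preserves the filtration by levels. Sliding one constraint past another in the $s$-direction shows that it commutes with $t$ and $\theta$ on the cohomology of each $X_k^I$. Replacing the input by $q$ times itself adds $1$ to each multiplicity in (ii). Hence $\nabla q=q(\nabla+t)$.

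\emph{Continuation maps and PSS.} Impose (i)$_s$ and (ii)$_s$ on solutions of the $s$-dependent equation, and let $s$ vary over $\R$. The sum of the two counts is a homotopy. The interior contributions cancel exactly as above, and the ends $s\to\pm\infty$ give the two compositions with $\nabla$.

For the PSS map, the end $s\to-\infty$ needs to be identified. In (i), the marked point collides with the filled-in point, which gives the quantum product with $h$. In (ii), the loop shrinks to a point, and its multiplicity is the exponent of $q$ in the input, which gives $tq\partial_q$. Their sum is the quantum connection, as in \cite{SW}.

\emph{The maps $\Sigma_y$.} We use the same homotopy, but now the circle must cross the side punctures. For this we add a third count.
\begin{enumerate}
\item[(iii)] Pairs for which $\arg f(\gamma(0))$ is the position of a side puncture. Each is counted with multiplicity $\iota(y_j)$, where $y_j$ is the capped input at that puncture.
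\end{enumerate}
There are two new kinds of contribution from the one-dimensional spaces.

First, in type (ii) the multiplicity jumps by $\sum_j\iota(y_j)$ as $s$ crosses $0$, because the caps of the side inputs are added. This happens at pairs with $\gamma(0)\in Z$. For each $j$, the set on which $\arg f$ is the position of the $j$-th puncture has boundary $Z$. So the spaces of type (iii) have ends at these same pairs, with total multiplicity $\sum_j\iota(y_j)$. We choose the sign of (iii) so that these cancel.

Second, a cylinder from $y_j$ to an orbit $y_j'$ may break off at the $j$-th puncture. In type (i) the marked point may lie on that cylinder. Then $\arg f(\gamma(0))$ is the position of the puncture, and the marked point can be any intersection point of the cylinder with $Y$. Such configurations are counted with multiplicity $\iota(y_j')-\iota(y_j)$. The same broken pairs occur as ends of type (iii), with multiplicity $\iota(y_j)$. The total multiplicity is $\iota(y_j')$, which depends only on the intermediate orbit. So the total contribution has the differential of $y$ as one of its inputs. The same is true of every other breaking at a side puncture. Since the differential of $y$ has level less than $\ell$, these terms vanish in $X_k^\ell$.

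Thus $\nabla\Sigma_y$ and $\Sigma_y\nabla$ are homotopic as maps to $X_k^\ell$. None of these homotopies lowers the degree in $(t,\theta)$, and they raise weights by amounts independent of $k$. So they respect the levels.

\emph{The Cartan relation.} Place $p$ marked points on the circle $\{s\}\times S^1$, at the angles of the side punctures, and constrain each by $h$. Let $s$ run over $(-\infty,0)$. As $s\to0$, the marked points enter the side ends and apply the cap product with $h$ to each input, which gives $\Sigma_{hy}$. As $s\to-\infty$, they lie on a sphere attached at the filled-in point. This is the domain defining $\Sigma_h$ in \cite{SW}, so we obtain $\Sigma_y\Sigma_h$. Hence the two maps are homotopic.
\end{proof}

\begin{thebibliography}{BSWX}

\bibitem[BH]{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).

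\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu, Quantum Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

\bibitem[BX]{BX} S. Bai and G. Xu, Integral Hamiltonian Floer theory: Foundations, arXiv:2606.15847.

\bibitem[CGG]{CGG} E. \c{C}ineli, V. Ginzburg and B. G\"urel, From pseudo-rotations to holomorphic curves via quantum Steenrod squares, arXiv:1909.11967.

\bibitem[Che]{Che} Z. Chen, On the exponential type conjecture, preprint, 2024.

\bibitem[EP]{EP} M. Entov and L. Polterovich, Calabi quasimorphism and quantum homology, \emph{Int. Math. Res. Not.} (2003).

\bibitem[Fed]{Fed} R. Fedorov, Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles, \emph{Int. Math. Res. Not.} (2018).

\bibitem[GG09]{GG09} V. Ginzburg and B. G\"urel, Action and index spectra and periodic orbits in Hamiltonian dynamics, \emph{Geom. Topol.} 13 (2009).

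\bibitem[GG10]{GG10} V. Ginzburg and B. G\"urel, Local Floer homology and the action gap, \emph{J. Symplectic Geom.} 8 (2010).

\bibitem[GG19]{GG19} V. Ginzburg and B. G\"urel, Conley conjecture revisited, \emph{Int. Math. Res. Not.} (2019).

\bibitem[Gin]{Gin} V. Ginzburg, The Conley conjecture, \emph{Ann. of Math.} 172 (2010).

\bibitem[Giv95]{Giv95} A. Givental, Homological geometry I. Projective hypersurfaces, \emph{Selecta Math.} 1 (1995).

\bibitem[Giv96]{Giv96} A. Givental, Equivariant Gromov--Witten invariants, \emph{Int. Math. Res. Not.} (1996).

\bibitem[GL]{GL} R. G\'erard and A. Levelt, Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires, \emph{Ann. Inst. Fourier} 23 (1973).

\bibitem[Hin]{Hin} N. Hingston, Subharmonic solutions of Hamiltonian equations on tori, \emph{Ann. of Math.} 170 (2009).

\bibitem[Ke]{Ke} H.-Z. Ke, On Conjecture $\mathcal O$ for projective complete intersections, preprint, 2018.

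\bibitem[Lee]{Lee} J. H. Lee, Quantum Steenrod operations of symplectic resolutions, preprint, 2023.

\bibitem[LS]{LS} F. Loeser and C. Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, \emph{Comment. Math. Helv.} 66 (1991).

\bibitem[Rez]{Rez} S. Rezchikov, Rational quantum cohomology of Steenrod uniruled manifolds, preprint, 2021.

\bibitem[S20]{S20} E. Shelukhin, Pseudo-rotations and Steenrod squares, arXiv:1905.05108.

\bibitem[S21]{S21} E. Shelukhin, Pseudo-rotations and Steenrod squares revisited, \emph{Math. Res. Lett.} 28 (2021).

\bibitem[S22]{S22} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} 195 (2022), arXiv:1905.04769.

\bibitem[Sei15]{Sei15} P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology, arXiv:1411.2639.

\bibitem[Sei18]{Sei18} P. Seidel, Connections on equivariant Hamiltonian Floer cohomology, arXiv:1612.07460.

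\bibitem[Shd]{Shd} N. Sheridan, On the Fukaya category of a Fano hypersurface in projective space, \emph{Publ. Math. IH\'ES} 124 (2016).

\bibitem[SW]{SW} P. Seidel and N. Wilkins, Covariant constancy of quantum Steenrod operations, arXiv:2102.06432.

\bibitem[SZ]{SZ} E. Shelukhin and J. Zhao, The $\Z/p\Z$-equivariant product-isomorphism in fixed point Floer cohomology, arXiv:1905.03666.

\bibitem[Wil]{Wil} N. Wilkins, Quantum Steenrod squares and the equivariant pair-of-pants in symplectic cohomology, arXiv:1810.02738; and A survey of equivariant operations on quantum cohomology for symplectic manifolds, arXiv:2409.01743.

\end{thebibliography}

\end{document}
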